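\documentclass[11pt]{amsart}
\usepackage[margin=3.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}{Proposition}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ob}{\mathcal{O}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[Minimal spheres in oblate ellipsoids]{The sharp threshold for non-planar minimal spheres in oblate 3-dimensional ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yau asked whether the minimal spheres of a 3-dimensional ellipsoid are all planar. For embedded spheres, we answer this question for every ellipsoid with semi-axes $(a,1,1,1)$, $a<1$: they are all planar if and only if $a\geq 1/\sqrt3$. No symmetry, area bound or index bound is assumed. For every $a<1$, we show that a non-planar embedded minimal sphere is a graph over the equator, and that its three long coordinates span the first Laplace eigenspace of its critical metric. We deduce that there are open sets of ellipsoids, far from the round sphere, with exactly four embedded minimal spheres. We also extend Ros' two-piece property to the longest axis of an arbitrary ellipsoid, and we give an explicit existence criterion that requires no rotational symmetry.
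\end{abstract}

\maketitle

The coordinate hyperplanes cut an ellipsoid of $\R^4$ along totally geodesic spheres. Yau \cite[Section 4]{Yau} asked whether such \emph{planar} spheres are the only minimal spheres of the ellipsoid. They are in the round sphere, by Almgren \cite{Alm}. Among embedded spheres, they still are when the semi-axes are close enough to each other, by White \cite{Whi}.

Later progress concerns existence. Haslhofer and Ketover \cite{HK} found a non-planar embedded minimal sphere when one semi-axis is large, and Talipov \cite{Tal} found three. Bettiol and Piccione \cite{BP} produced arbitrarily many in degenerating ellipsoids of revolution, by bifurcation. Petrides \cite{Pet} obtained examples by maximizing combinations of the first two Laplace eigenvalues on $\Sp^2$.

The answer to Yau's question therefore depends on the ellipsoid, and the problem is to find where it changes. This requires a uniqueness theorem far from the round metric. White's argument is perturbative and gives no explicit range. The classical uniqueness theorems for spheres rely on homogeneity \cite{AR,MMPR}, or on a family of solutions that realizes every tangent plane \cite{GM}, and neither is available here. We locate the transition exactly for the \emph{oblate} ellipsoids
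$$ \Ob_c=\{x\in\R^4\ ;\ c\,x_0^2+x_1^2+x_2^2+x_3^2=1\},\qquad c>1, $$
whose semi-axes are $(c^{-1/2},1,1,1)$.

\begin{theo}\label{theomain}
If $1<c\leq3$, every embedded minimal sphere in $\Ob_c$ is planar. If $c>3$, then $\Ob_c$ contains a non-planar embedded minimal sphere.
\end{theo}

To our knowledge, this is the first classification of embedded minimal spheres in any explicitly given non-round ellipsoid. We do not settle Yau's question for all ellipsoids. The thresholds for prolate ellipsoids ($c<1$) and for general semi-axes are not determined here, and Section \ref{secpresentation} states what we can prove in general.

The proof starts from the spectral description used in \cite{Pet}. Let
$$ \E_p=\{x\in\R^4\ ;\ \langle\Lambda x,x\rangle=1\},\qquad \Lambda=\mathrm{diag}(p_0,p_1,p_2,p_3),\quad p_i>0, $$
and let $\xi$ denote the Euclidean metric and its restrictions. On a minimal surface $\Sigma$ of $\E_p$, each coordinate $x_i$ solves the Laplace eigenvalue equation with eigenvalue $p_i$ for the \emph{critical metric}
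\begin{equation}\label{defg}
g_\Sigma=\frac{|H_\Sigma|}{|\Lambda x|}\,\xi ,
\end{equation}
where $H_\Sigma$ is the mean curvature vector of $\Sigma$ in $\R^4$. Petrides asked whether these eigenvalues lie at the bottom of the spectrum when $\Sigma$ is embedded. For the round sphere this is Yau's first eigenvalue conjecture. Our second theorem shows that the three long coordinates of an embedded minimal sphere in $\Ob_c$ are always at the bottom, and it describes all these spheres on both sides of the threshold. We write $x=(x_0,\eta)$ with $\eta\in\R^3$.

\begin{theo}\label{theograph}
Let $c>1$ and let $\Sigma\subset\Ob_c$ be an embedded minimal sphere. Then either $\Sigma=\Ob_c\cap\{\langle v,\eta\rangle=0\}$ for some $v\in\Sp^2$, or
$$ \Sigma=\Big\{\Big(u(\omega),\sqrt{1-c\,u(\omega)^2}\;\omega\Big)\ ;\ \omega\in\Sp^2\Big\} $$
for a smooth function $u:\Sp^2\to(-c^{-1/2},c^{-1/2})$. In both cases $\lambda_1(g_\Sigma)=1$, and the first eigenspace is spanned by $x_1,x_2,x_3$.
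\end{theo}

We call the surfaces of the first kind \emph{meridian spheres}, and those of the second kind \emph{graphs over the equator} $\Ob_c\cap\{x_0=0\}$. In \cite{Pet}, as in Fraser and Schoen \cite{FS}, spectral information controls the nodal sets, and the nodal sets lead to embeddedness. We argue in the opposite order. Embeddedness gives a two-piece property in the sense of Ros \cite{Ros}, the nodal sets then force $\Sigma$ to be a graph, and the spectral information comes last. Brendle \cite{Bre16} used a two-piece property in a similar way for self-shrinkers of genus zero. Here the graphs need not be planar, and the number $3$ comes from a separate estimate.

\begin{theo}\label{theorigidity}
If $1<c\leq3$, the only minimal graph over the equator of $\Ob_c$ is the equator.
\end{theo}

The Hopf differential of a minimal surface in $\Ob_c$ is not holomorphic in general, so Almgren's proof does not apply. We bound its $\bar\partial$-derivative from below by a weighted Bochner inequality. The weight is built from the angle between the graph and the meridians, and it is chosen so that the constant of the linearized problem holds for graphs of any size.

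\medskip

Section \ref{secpresentation} states our results on general ellipsoids and derives Theorem \ref{theomain} and two corollaries. Section \ref{seccomput} collects the formulas that we need. Section \ref{secgraph} proves the two-piece property and Theorem \ref{theograph}. Section \ref{secrigidity} proves Theorem \ref{theorigidity}, and Section \ref{secexistence} constructs the non-planar spheres.

\section{Detailed presentation of the results}\label{secpresentation}

Surfaces are smooth and connected, and $\Delta=-\dv\nabla$. The following theorem is the only place where the classification uses embeddedness. It holds in every ellipsoid and for every genus.

\begin{theo}\label{theotwopiece}
Let $v$ be a unit eigenvector of $\Lambda$ for its smallest eigenvalue, and let $\ell(x)=\langle v,x\rangle$. Let $\Sigma\subset\E_p$ be a closed embedded minimal surface not contained in $\{\ell=0\}$. Then $\Sigma\cap\{\ell>0\}$ and $\Sigma\cap\{\ell<0\}$ are connected.
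\end{theo}

For the round sphere this is Ros' theorem \cite{Ros}. The restriction to a longest axis cannot be dropped, see \cite[Remark 6.7]{BP}. In $\Ob_c$ the longest axes fill a 3-dimensional space, which is what makes the classification possible.

On the existence side, we have an explicit criterion.

\begin{theo}\label{theoexistence}
\emph{(i)} If $p_3\geq\max(p_1,p_2)$ and
\begin{equation}\label{criterion}
p_0>p_1+p_2+\frac{2p_1p_2}{p_1+p_2},
\end{equation}
then $\E_p$ contains a non-planar embedded minimal sphere.

\emph{(ii)} If $m\geq2$ is an integer and $c>\frac{m(m+1)}2$, then $\Ob_c$ contains a non-planar embedded minimal sphere that meets the equator along exactly $m$ great circles.
\end{theo}

The construction follows Lawson \cite{Law}. For large $c$, rotationally symmetric examples in $\Ob_c$ are already provided by \cite{BP}. The spheres in (ii) are not surfaces of revolution, and they are pairwise non-congruent.

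\begin{proof}[Proof of Theorem \ref{theomain}]
If $c\leq3$, Theorems \ref{theograph} and \ref{theorigidity} leave only the meridian spheres and the equator. If $c>3$, we apply Theorem \ref{theoexistence} (ii) with $m=2$.
\end{proof}

\subsection{Ellipsoids with exactly four embedded minimal spheres}

Wang and Zhou \cite{WZ} proved that a 3-sphere of positive Ricci curvature contains at least four embedded minimal spheres. This number is attained on open sets of ellipsoids in which the ratio of the extreme semi-axes approaches $\sqrt3$.

\begin{cor}
The segment $\{(c,1,1,1)\ ;\ 1\leq c<3\}$ has an open neighborhood $\mathcal U\subset(0,\infty)^4$ such that, for $p\in\mathcal U$, every embedded minimal sphere in $\E_p$ is planar. If in addition the $p_i$ are distinct, $\E_p$ contains exactly four embedded minimal spheres.
\end{cor}

\begin{proof}
Suppose that $\Sigma_j\subset\E_{p^j}$ are non-planar embedded minimal spheres, with $p^j\to(c,1,1,1)$ and $1\leq c<3$. We use the compactness theorem of Choi and Schoen \cite{CS}, for a smoothly convergent sequence of metrics whose limit has positive Ricci curvature (see also \cite{Whi}). A subsequence converges smoothly, with multiplicity one, to an embedded minimal sphere $\Sigma$. Hence $\lambda_k(g_{\Sigma_j})\to\lambda_k(g_\Sigma)$ for every $k$. The limit $\Sigma$ is planar, by Theorem \ref{theomain} if $c>1$ and by \cite{Alm} if $c=1$.

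The four coordinates are independent eigenfunctions on $\Sigma_j$. The spectrum of $g_\Sigma$ therefore contains $c,1,1,1$, counted with multiplicity. If $c=1$, this is false because the eigenvalue $1$ of a great sphere has multiplicity $3$. If $1<c<3$, it contradicts Proposition \ref{propspectrum}. The last assertion follows from the description of planar spheres in Section \ref{subsecgeneral}.
\end{proof}

\subsection{Ellipsoids with only planar spheres have bounded eccentricity}

Talipov \cite[Theorem 1.2]{Tal} proved the following. A 3-sphere with positive Ricci curvature and scalar curvature at least $R_0>0$ contains four distinct embedded minimal spheres, the $i$-th of which has area at most $12\pi(i+1)/R_0$. He applied this to elongated ellipsoids. Criterion \eqref{criterion} covers the remaining degenerations.

\begin{cor}
If the longest semi-axis of an ellipsoid is at least $7$ times the shortest, then the ellipsoid contains a non-planar embedded minimal sphere.
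\end{cor}

\begin{proof}
We may assume $1=p_0\geq p_3\geq p_2\geq p_1$ and $p_1\leq\frac1{49}$. If \eqref{criterion} holds, we are done. Otherwise $1\leq p_2+3p_1$, so $p_2\geq\frac{46}{49}$. Since $|\Lambda x|\leq1$ on $\E_p$, formula \eqref{eqh} shows that two principal curvatures are at least $p_2$ at each point. The scalar curvature is then at least $2p_2^2$. So there are two distinct embedded minimal spheres of area at most $18\pi(49/46)^2<65$.

A planar minimal sphere other than $\{x_1=0\}$ is a 2-dimensional ellipsoid with semi-axes at least $(7,1,1)$. Its area is at least
$$ 2\pi\int_{-\pi/2}^{\pi/2}\cos t\,\sqrt{49\cos^2t+\sin^2t}\,dt\geq7\pi^2>69 . $$
Hence one of the two spheres is not planar.
\end{proof}

\section{Critical metrics and minimal surfaces in ellipsoids}\label{seccomput}

\subsection{General ellipsoids}\label{subsecgeneral}

Set $D=|\Lambda x|$. The outer unit normal and the second fundamental form of $\E_p$ are
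\begin{equation}\label{eqh}
\nu=\frac{\Lambda x}{D},\qquad h(w,w')=\frac{\langle\Lambda w,w'\rangle}{D}.
\end{equation}
We write $\bar\nabla$ and $\Ric$ for the connection and the Ricci tensor of $\E_p$. A surface $\Sigma$ is minimal in $\E_p$ if and only if $\Delta x=(\tr_\Sigma h)\nu$ in the induced metric, that is,
\begin{equation}\label{eqminimal}
\Delta x=\rho\,\Lambda x,\qquad \rho=\frac{\tr_\Sigma\Lambda}{D^2}.
\end{equation}
Thus the metric \eqref{defg} is $g_\Sigma=\rho\,\xi$, and $\Delta_{g_\Sigma}x_i=p_ix_i$.

Eigenfunctions with distinct eigenvalues are independent. So if a closed minimal surface lies in a hyperplane, it is the section $\E_p\cap v^\perp$ for an eigenvector $v$ of $\Lambda$. Conversely, these sections are fixed sets of reflections, so they are totally geodesic.

\begin{prop}\label{propsubstatic}
Let $\ell$ be as in Theorem \ref{theotwopiece}, let $\eps>0$ and $V=\ell+\eps$. At each point of $\E_p\cap\{\ell\geq0\}$, every orthonormal tangent frame $(e,Z_1,Z_2)$ satisfies
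$$ V\Ric(e,e)+\bar\nabla^2V(Z_1,Z_1)+\bar\nabla^2V(Z_2,Z_2)>0 . $$
\end{prop}

\begin{proof}
Set $\mu=\min_ip_i/D$. Then $\bar\nabla^2V=-\langle v,\nu\rangle h=-\mu\ell h$, and $h=\mu\xi+b$ with $b\geq0$. By the Gauss equation and the Cauchy--Schwarz inequality for $b$,
$$ \Ric(e,e)=\sum_{i=1}^2\Big((\mu+b(e,e))\,h(Z_i,Z_i)-b(e,Z_i)^2\Big)\geq\mu\sum_{i=1}^2h(Z_i,Z_i)>0 . $$
The quantity in the statement is therefore at least $\eps\Ric(e,e)>0$.
\end{proof}

\subsection{Computations in oblate ellipsoids}

On $\Ob_c$ we set
\begin{equation}\label{eqnotation}
f=|\eta|,\qquad \alpha=\frac1{D^2},\qquad \kappa=\frac{c-1}{D^4},\qquad \psi=-\frac{c\,x_0}{D},\qquad Y=D\,\bar\nabla x_0 .
\end{equation}
We have $f^2=1-cx_0^2$ and
\begin{equation}\label{eqD}
D^2=1+c(c-1)x_0^2=f^2+c(1-f^2),\qquad |Y|=f,\qquad \psi^2=1-\alpha f^2 .
\end{equation}
The field $Y$ is tangent to the meridians, which are the fibers of $x\mapsto\eta/|\eta|$. From $h=D^{-1}(\xi+(c-1)dx_0^2)$ and $\bar\nabla^2x_0=-cx_0D^{-1}h$, we obtain
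\begin{equation}\label{eqY}
\bar\nabla Y=\psi\,\mathrm{Id},\qquad \bar\nabla f^2=2\psi Y,\qquad \bar\nabla\psi=-\frac{c}{D^4}Y=-(\alpha+\kappa f^2)Y .
\end{equation}
The principal curvatures of $\Ob_c$ are $1/D$ on $Y^\perp$ and $c/D^3$ along $Y$, so
\begin{equation}\label{eqRic}
\Ric=(2\alpha+\kappa f^2)\,\xi+\kappa\,Y\otimes Y .
\end{equation}

Now let $\Sigma\subset\Ob_c$ be minimal, with unit normal $n$ and Gauss curvature $K$. Let $A=-\bar\nabla n$ be its shape operator, which we also view as a trace-free symmetric tensor. We decompose
$$ Y=X+Nn,\qquad X=D\,\nabla x_0,\qquad |X|^2+N^2=f^2 . $$

\begin{prop}
On $\Sigma$ we have
\begin{gather}
\nabla X=\psi\,\mathrm{Id}+NA,\qquad \nabla N=-AX,\qquad |\nabla N|^2=\tfrac12|A|^2|X|^2,\label{eqfirst}\\
\dv A=-\kappa NX,\qquad K=\alpha+\kappa|X|^2-\tfrac12|A|^2 .\label{eqGC}
\end{gather}
At the points where $N>0$, we also have
\begin{align}
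\Delta\ln N&=|A|^2-\kappa|X|^2+\frac{|\nabla N|^2}{N^2},\label{eqlogN}\\
\Delta\ln f&=(\alpha+\kappa f^2)\frac{|X|^2}{f^2}-\frac{2\psi^2N^2}{f^4}.\label{eqlogf}
\end{align}
\end{prop}

Equivalent forms of the equations for $X$, $N$ and $\dv A$ appear in \cite[Section 3]{Pet}.

\begin{proof}
The first two identities in \eqref{eqfirst} are the tangential and normal parts of $\bar\nabla Y=\psi\,\mathrm{Id}$. The third follows from $A^2=\frac12|A|^2\mathrm{Id}$.

The contracted Codazzi equation reads $\dv A=-\Ric(n,\cdot)$ on $T\Sigma$, and \eqref{eqRic} gives the first part of \eqref{eqGC}. The second part is the Gauss equation, because the sectional curvature of the plane $T\Sigma$ is $\det(h|_{T\Sigma})=\alpha+\kappa|X|^2$.

Next,
$$ \Delta N=\langle\dv A,X\rangle+\langle A,\nabla X\rangle=(|A|^2-\kappa|X|^2)N, $$
which gives \eqref{eqlogN}. Finally, $\nabla\ln f=\psi X/f^2$ and $\dv X=2\psi$. By \eqref{eqY},
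$$ \dv\nabla\ln f=\frac{2\psi^2-(\alpha+\kappa f^2)|X|^2}{f^2}-\frac{2\psi^2|X|^2}{f^4}, $$
which is \eqref{eqlogf}.
\end{proof}

\subsection{The spectrum of the planar spheres}

\begin{prop}\label{propspectrum}
Let $c>1$. The critical metric of the equator of $\Ob_c$ has eigenvalues $\frac{l(l+1)}2$, $l\geq0$. The critical metric of a meridian sphere has $\lambda_1=1$, with multiplicity $2$.
\end{prop}

\begin{proof}
The equator is a unit sphere on which $\rho=2$. On the meridian sphere $\{x_3=0\}$, we expand in Fourier modes with respect to the argument of $x_1+ix_2$, which gives one Sturm--Liouville problem per mode.

In the mode $0$, the eigenfunction $x_0$ changes sign once, so the first two eigenvalues are $0$ and $c>1$. In the modes $\pm1$, the eigenfunctions $x_1\pm ix_2$ have the positive profile $f$, so the lowest eigenvalue is $1$ and it is simple in each of them. The lowest eigenvalue of the higher modes is strictly larger.
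\end{proof}

\section{From embeddedness to graphs and proof of Theorem \ref{theograph}}\label{secgraph}

\subsection{Nodal domains of the long coordinates}

We prove Theorem \ref{theotwopiece}. Ros' proof in the round sphere solves a Plateau problem. We use instead Frankel's second variation argument \cite{Fra}, in the conformal metric $(\ell+\eps)^{-2}\xi$. Conformal changes of this kind, under a curvature condition like that of Proposition \ref{propsubstatic}, were used by Brendle \cite{Bre13}. We will not need $\Sigma$ to meet $\{\ell=0\}$ transversally.

Since $v$ can be replaced by $-v$, it is enough to treat $\{\ell>0\}$. Suppose that $\Sigma\cap\{\ell>0\}$ is the disjoint union of two non-empty open subsets $U_1$ and $U_2$. Call a rectifiable curve \emph{admissible} if it joins $U_1$ to $U_2$ in $\E_p\cap\{\ell>0\}$. For $\eps\geq0$, set
$$ L_\eps(\gamma)=\int_\gamma\frac{ds}{\ell+\eps}, $$
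and let $d<\infty$ be the infimum of $L_0$ over admissible curves.

\medskip

\textbf{Step 1}: There is $\delta>0$ such that every admissible curve with $L_0\leq d+1$ lies in $\{\ell>\delta\}$.

\medskip

\textbf{Proof of Step 1}: Let $\gamma$ be such a curve and let $t=\min_\gamma\ell>0$. Since $|\bar\nabla\ell|\leq1$, the oscillation of $\ln\ell$ along $\gamma$ is at most $d+1$. Hence $\ell\leq e^{d+1}t$ on $\gamma$, and the length of $\gamma$ is at most $(d+1)e^{d+1}t$.

Because $\Sigma$ is compact and embedded, its intrinsic distance is bounded by a constant times the ambient distance. The endpoints of $\gamma$ are therefore joined by a geodesic of $\Sigma$ of length at most $Ct$. The Hessian of $\ell|_\Sigma$ is bounded, and $\ell\geq t$ at both endpoints. So $\ell\geq t-C't^2$ along this geodesic, where $C$ and $C'>0$ depend only on $\Sigma$ and $d$. The geodesic joins $U_1$ to $U_2$ in $\Sigma$, so $\ell$ vanishes somewhere on it. This forces $t\geq1/C'$.

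\medskip

\textbf{Step 2}: For small $\eps>0$, the functional $L_\eps$ has a local minimizer among admissible curves.

\medskip

\textbf{Proof of Step 2}: Fix an admissible $\gamma_0$ with $L_0(\gamma_0)\leq d+\frac12$. It lies in the compact set $\mathcal K=\E_p\cap\{\ell\geq\delta\}$. The sets $U_i\cap\mathcal K$ are compact and disjoint, so some curve $\gamma$ minimizes $L_\eps$ among the curves that join them in $\mathcal K$. For small $\eps$,
$$ L_0(\gamma)\leq\Big(1+\frac\eps\delta\Big)L_\eps(\gamma)\leq\Big(1+\frac\eps\delta\Big)L_0(\gamma_0)\leq d+1 . $$
By Step 1, $\gamma$ lies in the interior of $\mathcal K$.

\medskip

\textbf{Step 3}: The second variation at $\gamma$ gives a contradiction.

\medskip

\textbf{Proof of Step 3}: Set $V=\ell+\eps$ and $w=1/V$. The curve $\gamma$ is a non-constant geodesic of $w^2\xi$, orthogonal to $\Sigma$ at both ends. We parametrize it on $[0,s_0]$ by $\xi$-arc length and set $e=\gamma'$. The geodesic equation is $w\bar\nabla_ee=(\bar\nabla w)^\perp$.

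Let $(Z_1,Z_2)$ be an orthonormal frame of $e^\perp$ along $\gamma$, parallel for the normal connection. At both ends it is a frame of $T\Sigma$. So each $Z_i$ is generated by a variation of $\gamma$ with endpoints on $\Sigma$. The second derivative of $L_\eps$ along this variation is
\begin{multline*}
I_i=\int_0^{s_0}\Big(\bar\nabla^2w(Z_i,Z_i)+2\langle\bar\nabla w,Z_i\rangle\langle\bar\nabla_eZ_i,e\rangle-w\,\mathrm{sec}(e,Z_i)\Big)ds\\
+\Big[w\,A(Z_i,Z_i)\langle n,e\rangle\Big]_0^{s_0},
\end{multline*}
where $\mathrm{sec}$ is the sectional curvature of $\E_p$. The geodesic equation gives $\langle\bar\nabla_eZ_i,e\rangle=-\langle\bar\nabla w,Z_i\rangle/w$. Moreover $\bar\nabla^2w-2w^{-1}dw\otimes dw=-V^{-2}\bar\nabla^2V$. In the sum over $i$, the boundary terms vanish because $\Sigma$ is minimal. Proposition \ref{propsubstatic} then gives
$$ I_1+I_2=-\int_0^{s_0}\frac1{V^2}\Big(V\Ric(e,e)+\sum_{i=1}^2\bar\nabla^2V(Z_i,Z_i)\Big)ds<0 . $$
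This contradicts Step 2 and proves Theorem \ref{theotwopiece}. \qed

\subsection{Proof of Theorem \ref{theograph}}

Meridian spheres are covered by Proposition \ref{propspectrum}, so we assume that $\Sigma$ is not one of them. For each $v\in\Sp^2$, the function $\ell_v=\langle v,\eta\rangle$ is then a non-zero eigenfunction of $g_\Sigma$ with eigenvalue $1$. Since $c>1$, Theorem \ref{theotwopiece} shows that it has exactly two nodal domains.

\medskip

\textbf{Step 1}: $\Sigma$ is a graph over the equator.

\medskip

\textbf{Proof of Step 1}: The argument is that of \cite{FS} and \cite[Section 3]{Pet}. Suppose that $\ell_v$ and $\nabla\ell_v$ vanish at a point $z\in\Sigma$. By the local structure of nodal sets \cite{Che}, a neighborhood of $z$ is divided into at least four sectors on which the sign of $\ell_v$ alternates. Take four consecutive sectors. The two positive ones are joined by a simple loop through $z$ in $\{\ell_v>0\}\cup\{z\}$. The two negative ones are joined by a simple loop through $z$ in $\{\ell_v<0\}\cup\{z\}$. These loops cross at $z$ and meet nowhere else, which is impossible on a sphere.

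Hence, in any chart, no $v\neq0$ is orthogonal to $\eta$, $\partial_1\eta$ and $\partial_2\eta$ at the same point. It follows that $\eta$ does not vanish and that $\omega=\eta/|\eta|:\Sigma\to\Sp^2$ is a local diffeomorphism. It is then a covering of $\Sp^2$, hence a diffeomorphism.

\medskip

It remains to find the first eigenspace. We identify $\Sigma$ with the round sphere $(\Sp^2,\sigma)$ through $\omega$. For a function $\varphi$, we set
$$ M_\varphi=\nabla_\sigma^2\varphi+\varphi\sigma,\qquad Q(\varphi)=\int_\Sigma\big(|\nabla(f\varphi)|^2-\rho f^2\varphi^2\big)dA . $$
We must show that $Q$ has index one and that its kernel consists of the linear functions of $\omega$. We do this by identifying $Q$ with a mixed volume form. For graphs of polytopes, the analogous identification is due to Izmestiev \cite{Izm}.

\medskip

\textbf{Step 2}: There is a function $s>0$ with $M_s>0$ such that, for $T=\cof M_s$,
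$$ Q(\varphi)=-\int_{\Sp^2}\varphi\,\langle T,M_\varphi\rangle\,dA_\sigma . $$

\textbf{Proof of Step 2}: The component of $\Delta\eta=\rho\eta$ along $\omega$ is $\Delta f+f|\nabla\omega|^2=\rho f$. Therefore
$$ Q(\varphi)=\int_\Sigma f^2\big(|\nabla\varphi|^2-|\nabla\omega|^2\varphi^2\big)dA=\int_{\Sp^2}\big(T(\nabla_\sigma\varphi,\nabla_\sigma\varphi)-(\tr_\sigma T)\varphi^2\big)dA_\sigma , $$
where the positive definite symmetric tensor $T$ is defined by $T(\nabla_\sigma\varphi,\nabla_\sigma\varphi)\,dA_\sigma=f^2|\nabla\varphi|^2dA$.

By \eqref{eqminimal}, the coordinates $\omega_i$ lie in the kernel of $Q$. Since $M_{\omega_i}=0$, their Euler--Lagrange equations reduce to $\dv_\sigma T=0$. The formula for $Q$ follows by integration by parts.

The equation $\dv_\sigma T=0$ also says that $B=\cof T$ is a Codazzi tensor. Viewed as a 1-form with values in $T\Sp^2\subset\R^3$, the tensor $B$ is then closed. So $B=d\tau$ for a map $\tau:\Sp^2\to\R^3$, and $s=\langle\tau,\omega\rangle$ satisfies $M_s=B>0$. Thus $s$ is the support function of a smooth convex body. After a translation that puts the origin inside this body, we have $s>0$.

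\medskip

\textbf{Step 3}: $Q$ has index one, and its kernel is spanned by $\omega_1,\omega_2,\omega_3$.

\medskip

\textbf{Proof of Step 3}: This is Hilbert's form of Minkowski's quadratic inequality. We recall the short proof of Shenfeld and van Handel \cite{SvH}. The elliptic operator
$$ \mathcal A\varphi=\frac{s\,\langle T,M_\varphi\rangle}{2\det T} $$
is self-adjoint for the measure $d\mathfrak m=2s^{-1}\det T\,dA_\sigma$, and $Q(\varphi)=-\int\varphi\,\mathcal A\varphi\,d\mathfrak m$. Since $\mathcal As=s$ and $s>0$, the largest eigenvalue of $\mathcal A$ is $1$, and it is simple.

We have $\langle T,M_\varphi\rangle^2\geq4\det T\det M_\varphi$ and $\dv_\sigma\cof M_\varphi=0$. Integrating by parts twice gives
$$ \int(\mathcal A\varphi)^2d\mathfrak m\geq\int s\,\langle\cof M_\varphi,M_\varphi\rangle\,dA_\sigma=\int\varphi\,\langle\cof M_\varphi,M_s\rangle\,dA_\sigma=\int\varphi\,\mathcal A\varphi\,d\mathfrak m . $$
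So $\mathcal A$ has no eigenvalue in $(0,1)$, and $Q$ has index one.

If $\mathcal A\varphi=0$, equality holds above, so $\langle T,M_\varphi\rangle=0$ and $\det M_\varphi=0$ everywhere. Since $T>0$, this gives $M_\varphi=0$, and $\varphi$ is linear. Theorem \ref{theograph} is proved. \qed

\section{Proof of Theorem \ref{theorigidity}}\label{secrigidity}

\subsection{A weighted inequality for quadratic differentials}

The following is the Bochner--Kodaira inequality for the square of the canonical bundle.

\begin{prop}\label{propbochner}
Let $A$ be a trace-free symmetric 2-tensor on a closed oriented surface with Gauss curvature $K$. For every smooth function $W>0$,
$$ \int W|\dv A|^2\,dA\geq\int W\Big(2K-\frac12\Delta\ln W\Big)|A|^2\,dA . $$
\end{prop}

\begin{proof}
In a conformal coordinate $z$, write the metric as $e^{2\beta}|dz|^2$ and set $q=A_{11}-iA_{12}$. Then
$$ |A|^2=2e^{-4\beta}|q|^2,\qquad |\dv A|^2=4e^{-6\beta}|q_{\bar z}|^2 . $$
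The weight $e^{-\phi}=We^{-4\beta}$ defines a Hermitian metric on quadratic differentials. Its Chern connection has the components $q_z-\phi_zq$ and $q_{\bar z}$. Integrating by parts twice, we get
$$ \int|q_{\bar z}|^2e^{-\phi}=\int|q_z-\phi_zq|^2e^{-\phi}-\int\phi_{z\bar z}|q|^2e^{-\phi}. $$
Here each integrand is multiplied by the Euclidean area element of the chart, and the resulting densities are globally defined. We discard the first term on the right and use $-4\phi_{z\bar z}=e^{2\beta}(4K-\Delta\ln W)$.
\end{proof}

\subsection{Application to minimal graphs}

Let $1<c\leq3$ and let $\Sigma$ be a minimal graph over the equator. It is transverse to $Y$, so we may choose $n$ such that $N>0$. Then $0<N\leq f\leq1$.

\medskip

\textbf{Step 1}: We have
\begin{equation}\label{eqidentity}
\int_\Sigma\kappa|X|^2\,dA=\int_\Sigma\frac{|A|^2}{N^2}\Big(N^2+\frac{|X|^2}2\Big)dA .
\end{equation}

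\textbf{Proof of Step 1}: We integrate \eqref{eqlogN} and use the last identity in \eqref{eqfirst}.

\medskip

\textbf{Step 2}: We have
\begin{equation}\label{eqinequality}
\int_\Sigma f\kappa^2|X|^2\,dA\geq\int_\Sigma\frac{|A|^2}{N^2}\Big(\frac{1+\alpha f^2}{f^3}\,N^2+\frac{3\alpha}{f}\,\frac{|X|^2}2\Big)dA .
\end{equation}

\textbf{Proof of Step 2}: We apply Proposition \ref{propbochner} with
$$ W=\frac f{N^2}. $$
By \eqref{eqGC}, $W|\dv A|^2=f\kappa^2|X|^2$. In the curvature term, the power $N^{-2}$ cancels the contribution $-|A|^2$ of the Gauss equation. Indeed, \eqref{eqGC}, \eqref{eqlogN} and \eqref{eqlogf} give
\begin{align*}
2K-\frac12\Delta\ln W&=2K+\Delta\ln N-\frac12\Delta\ln f\\
&=2\alpha+\frac{\psi^2N^2}{f^4}-\frac{\alpha|X|^2}{2f^2}+\frac{\kappa|X|^2}2+\frac{|\nabla N|^2}{N^2}.
\end{align*}
The last two terms are non-negative. In the others, we substitute $2\alpha=2\alpha(N^2+|X|^2)/f^2$ and $\psi^2=1-\alpha f^2$. This gives
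$$ 2K-\frac12\Delta\ln W\geq\frac{1+\alpha f^2}{f^4}\,N^2+\frac{3\alpha}{f^2}\,\frac{|X|^2}2 , $$
and \eqref{eqinequality} follows.

\medskip

\textbf{Step 3}: The coefficients $\frac{1+\alpha f^2}{f^3}$ and $\frac{3\alpha}f$ are at least $2$.

\medskip

\textbf{Proof of Step 3}: Since $c\leq3$, \eqref{eqD} gives $D^2\leq3-2f^2$, that is, $\alpha\geq(3-2f^2)^{-1}$. Hence
$$ \frac{1+\alpha f^2}{f^3}-2\geq\frac{4f^5-6f^3-f^2+3}{f^3(3-2f^2)}=\frac{(1-f)^2(4f^3+8f^2+6f+3)}{f^3(3-2f^2)}\geq0 . $$
The maximum of $f(3-2f^2)$ on $[0,1]$ is $\sqrt2$, so $3\alpha/f\geq3/\sqrt2>2$.

\medskip

\textbf{Conclusion}: By Steps 1 and 3, the right-hand side of \eqref{eqinequality} is at least $2\int_\Sigma\kappa|X|^2dA$. Therefore
$$ \int_\Sigma(2-f\kappa)\,\kappa|X|^2\,dA\leq0 . $$
We have $0<\kappa\leq c-1\leq2$, so $2-f\kappa\geq0$. This inequality is strict where $x_0\neq0$, because $f<1$ there. Hence $X=D\nabla x_0$ vanishes wherever $x_0\neq0$, so $x_0$ is constant on $\Sigma$. The equation $\Delta x_0=c\rho x_0$ then gives $x_0=0$, and $\Sigma$ is the equator. \qed

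\section{Proof of Theorem \ref{theoexistence}}\label{secexistence}

We treat the two cases together, with $m=2$ in case (i) and $p=(c,1,1,1)$ in case (ii). Write $\zeta=x_1+ix_2$ and set
$$ \mathcal B=\Big\{x\in\E_p\ ;\ x_0\geq0,\ \zeta=re^{i\theta},\ r\geq0,\ 0\leq\theta\leq\frac\pi m\Big\},\qquad \Omega=\mathcal B\cap\{x_0=0\}. $$
The set $\mathcal B$ is a 3-ball with three totally geodesic faces, which meet at angles at most $\pi/2$. The face $\Omega$ is a lune. Its boundary $\Gamma$ consists of two geodesic arcs joining the points $(0,0,0,\pm p_3^{-1/2})$. The half-turns
$$ R_j(x_0,\zeta,x_3)=\big(-x_0,\;e^{2\pi ij/m}\bar\zeta,\;x_3\big),\qquad j\in\mathbb Z/m\mathbb Z, $$
are isometries of $\E_p$, and $R_0$, $R_1$ fix the two arcs of $\Gamma$.

\medskip

\textbf{Step 1}: $\Omega$ does not minimize area among the disks of $\mathcal B$ bounded by $\Gamma$.

\medskip

\textbf{Proof of Step 1}: The sphere $P=\E_p\cap\{x_0=0\}$ is totally geodesic, with unit normal $n=(1,0,0,0)$. The Gauss equation gives $\Ric(n,n)=h(n,n)\tr_Ph=p_0\rho$. The function $u=\mathrm{Im}\,\zeta^m$ is positive inside $\Omega$ and vanishes on $\Gamma$.

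In case (ii), $u$ is a spherical harmonic and $\Delta u=\frac{m(m+1)}2\rho u$. In case (i), $u=2x_1x_2$. On $P$ we have $\langle\nabla x_1,\nabla x_2\rangle=-\nu_1\nu_2=-p_1p_2x_1x_2/D^2$, and $\rho D^2=\tr_P\Lambda\geq p_1+p_2$. So \eqref{eqminimal} gives, on $\Omega$,
$$ \Delta u=\Big((p_1+p_2)\rho+\frac{2p_1p_2}{D^2}\Big)u\leq\Big(p_1+p_2+\frac{2p_1p_2}{p_1+p_2}\Big)\rho u . $$
In both cases, $\int_\Omega(|\nabla u|^2-p_0\rho u^2)\,dA<0$. For small $t>0$, the disk
$$ \big\{(tu,\sqrt{1-p_0t^2u^2}\;\eta)\ ;\ (0,\eta)\in\Omega\big\} $$
lies in $\mathcal B$, is bounded by $\Gamma$, and has smaller area than $\Omega$.

\medskip

\textbf{Step 2}: $\Gamma$ bounds an embedded minimal disk whose interior lies in the interior of $\mathcal B$.

\medskip

\textbf{Proof of Step 2}: We use the theorem of Meeks and Yau \cite[Theorem 1]{MY}. Consider a compact 3-manifold with piecewise smooth mean convex boundary and interior angles less than $\pi$. Every null-homotopic Jordan curve in its boundary spans a conformal minimal disk of least area in the manifold, and this disk is embedded.

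Let $\Phi$ be such a disk for $\Gamma\subset\partial\mathcal B$. By \eqref{eqminimal}, the three linear functions that define $\mathcal B$ are non-negative and superharmonic along $\Phi$. Each of them is therefore either identically zero or positive in the interior. The two that involve $\zeta$ do not vanish identically on $\Gamma$. If $x_0$ vanished identically, the disk would be $\Omega$, which Step 1 excludes.

\medskip

\textbf{Step 3}: The disk extends by reflection to an embedded minimal sphere.

\medskip

\textbf{Proof of Step 3}: We parametrize $\Phi$ conformally by the closed sector $\{0\leq\arg z\leq\pi/m\}$ of the Riemann sphere. We do so in such a way that $0$ and $\infty$ go to the vertices of $\Gamma$, and the positive real axis goes to the arc fixed by $R_0$. The rule
$$ \Phi(e^{2\pi ij/m}\bar z)=R_j\Phi(z) $$
extends $\Phi$ to a continuous map of finite energy on the whole Riemann sphere.

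The disk is smooth up to the open arcs of $\Gamma$ \cite{HH}. By the reflection principle (see \cite{Law}), the extension is conformal and harmonic away from $0$ and $\infty$. These two singularities are removable \cite{SU}. So $\Phi$ is a branched minimal immersion of a sphere.

By Step 2, the $2m$ open sectors are mapped injectively into the $2m$ disjoint open wedges $\{j\pi/m<\arg\zeta<(j+1)\pi/m\}$. The $2m$ rays are mapped injectively onto distinct arcs in the walls of these wedges. Thus $\Phi$ is injective. A branched minimal immersion into a 3-manifold is not injective near a branch point \cite{GOR}, so $\Phi$ is an embedding.

The image meets $\{x_0=0\}$ exactly along the $2m$ arcs, which form $m$ great circles in case (ii). These arcs span the hyperplane $\{x_0=0\}$, and the image is not contained in it. The sphere is therefore not planar. \qed

\begin{thebibliography}{MMPR}

\bibitem[AR]{AR} U. Abresch, H. Rosenberg, \emph{A Hopf differential for constant mean curvature surfaces in $\Sp^2\times\R$ and $\mathbb H^2\times\R$}, Acta Math. 193 (2004).

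\bibitem[Alm]{Alm} F. J. Almgren, \emph{Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem}, Ann. of Math. 84 (1966).

\bibitem[BP]{BP} R. G. Bettiol, P. Piccione, \emph{Nonplanar minimal spheres in ellipsoids of revolution}, arXiv:2111.14995.

\bibitem[Br1]{Bre13} S. Brendle, \emph{Constant mean curvature surfaces in warped product manifolds}, Publ. Math. IH\'ES 117 (2013).

\bibitem[Br2]{Bre16} S. Brendle, \emph{Embedded self-similar shrinkers of genus 0}, Ann. of Math. 183 (2016).

\bibitem[Che]{Che} S.-Y. Cheng, \emph{Eigenfunctions and nodal sets}, Comment. Math. Helv. 51 (1976).

\bibitem[CS]{CS} H. I. Choi, R. Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. 81 (1985).

\bibitem[Fra]{Fra} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. 83 (1966).

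\bibitem[FS]{FS} A. Fraser, R. Schoen, \emph{Sharp eigenvalue bounds and minimal surfaces in the ball}, Invent. Math. 203 (2016).

\bibitem[GM]{GM} J. A. G\'alvez, P. Mira, \emph{Uniqueness of immersed spheres in three-manifolds}, J. Differential Geom. 116 (2020).

\bibitem[GOR]{GOR} R. Gulliver, R. Osserman, H. Royden, \emph{A theory of branched immersions of surfaces}, Amer. J. Math. 95 (1973).

\bibitem[HK]{HK} R. Haslhofer, D. Ketover, \emph{Minimal 2-spheres in 3-spheres}, Duke Math. J. 168 (2019).

\bibitem[HH]{HH} E. Heinz, S. Hildebrandt, \emph{Some remarks on minimal surfaces in Riemannian manifolds}, Comm. Pure Appl. Math. 23 (1970).

\bibitem[Izm]{Izm} I. Izmestiev, \emph{The Colin de Verdi\`ere number and graphs of polytopes}, Israel J. Math. 178 (2010).

\bibitem[Law]{Law} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970).

\bibitem[MMPR]{MMPR} W. H. Meeks, P. Mira, J. P\'erez, A. Ros, \emph{Constant mean curvature spheres in homogeneous three-spheres}, arXiv:1308.2612.

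\bibitem[MY]{MY} W. H. Meeks, S.-T. Yau, \emph{The existence of embedded minimal surfaces and the problem of uniqueness}, Math. Z. 179 (1982).

\bibitem[Pet]{Pet} R. Petrides, \emph{Laplace eigenvalues and non-planar minimal spheres into 3-dimensional ellipsoids}, arXiv:2304.12119.

\bibitem[Ros]{Ros} A. Ros, \emph{A two-piece property for compact minimal surfaces in a three-sphere}, Indiana Univ. Math. J. 44 (1995).

\bibitem[SU]{SU} J. Sacks, K. Uhlenbeck, \emph{The existence of minimal immersions of 2-spheres}, Ann. of Math. 113 (1981).

\bibitem[SvH]{SvH} Y. Shenfeld, R. van Handel, \emph{Mixed volumes and the Bochner method}, Proc. Amer. Math. Soc. 147 (2019).

\bibitem[Tal]{Tal} T. Talipov, \emph{Minimal spheres and scalar curvature}, arXiv:2605.21607.

\bibitem[WZ]{WZ} Z. Wang, X. Zhou, \emph{Existence of four minimal spheres in $S^3$ with a bumpy metric}, arXiv:2305.08755.

\bibitem[Whi]{Whi} B. White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. 40 (1991).

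\bibitem[Yau]{Yau} S.-T. Yau, \emph{Nonlinear analysis in geometry}, Enseign. Math. 33 (1987).

\end{thebibliography}

\end{document}
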